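# Non-Crossing Pairings and Optimal Quantum Expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the smallest second singular value that a unital quantum channel with $d\ge3$ Kraus operators can have in the limit of large dimension. It equals $2/\sqrt{d+2}$ and is approached by self-adjoint channels. This is strictly less than the Ramanujan value $2\sqrt{d-1}/d$, which answers a question of Hastings in the negative. The constant arises as the growth rate of an exponential functional of a uniformly random Dyck path.

## 1 Introduction

This paper is about how fast a quantum channel with few Kraus operators can mix. A *unital channel of degree $d$* on the $N\times N$ matrices $M_N$ is a map
$$\Phi(X)=\sum_{i=1}^dK_iXK_i^*,\qquad \sum_iK_i^*K_i=\sum_iK_iK_i^*=1 .$$
Let $\rho(\Phi)$ be its norm on the traceless matrices, equipped with the Hilbert–Schmidt norm. Channels of fixed degree with $\rho$ bounded away from $1$ are called *quantum expanders* [4, 15].

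Hastings [15] considered self-adjoint channels whose Kraus operators are multiples of unitaries. He proved the Alon–Boppana bound $\rho(\Phi)\ge2\sqrt{d-1}/d-o(1)$ for them and showed that Haar unitaries attain it; see also Pisier [18] and Bordenave–Collins [5]. He asked whether the bound holds for all self-adjoint channels. Random channels with non-unitary Kraus operators have since been shown to reach the order $d^{-1/2}$ [11, 16]. To our knowledge the optimal constant was not known for any $d\geq3$, nor was any family known to beat the Ramanujan value. The classical analogue for weighted graphs is studied in [8, 22].

Our moment computation resembles that of Ortmann [17]. He writes a moment as a Catalan number times the expectation of an exponential functional of a uniformly random non-crossing partition. The edge of the support is then read off from the growth rate of this expectation. His method needs non-negative weights. We obtain such weights for an arbitrary channel by expanding its powers in completely positive maps. Our functional depends on the heights of a Dyck path rather than on its descents, and we evaluate it by an explicit exponential tilt. Dyck paths were used for Alon–Boppana bounds on graphs by Rahman [20].

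The expansion gives the lower bound at once. It also shows what an optimal channel should look like: every term but one should have negligible trace. We construct such channels by rescaling Gaussian matrices, and use the same tilt to exclude outlying eigenvalues.

### Statement of Results

Throughout, $d\ge3$ is fixed, $q\in(0,1)$ is defined by $q+q^{-1}=d$, and
$$\lambda=\frac2{\sqrt{d+2}}=\frac{2\sqrt q}{1+q}.$$
Constants $c,C>0$ may depend on $d$ and may change from line to line.

**Theorem 1.1.** *The minimum of $\rho(\Phi)$ over unital channels of degree $d$ on $M_N$ converges to $\lambda$ as $N\to\infty$. More precisely:*

*(a) Every such channel satisfies $\rho(\Phi)\ge\lambda-C\log\log N/\log N$ for $N\ge3$.*

*(b) For every $\varepsilon>0$ and all large $N$ there is such a channel with Hermitian Kraus operators and $\rho(\Phi)\le\lambda+\varepsilon$.*

The channels in (b) are self-adjoint, and $\lambda<2\sqrt{d-1}/d$ because $d^2<(d-1)(d+2)$. So Hastings' question has a negative answer in every degree $d\geq 3$.

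Part (b) rests on a result in free probability. Let $s_1,\dots,s_d$ be free standard semicircular variables, generating the C\*-algebra $\mathcal A$ with faithful trace $\tau$.

**Theorem 1.2.** *There is a positive invertible $P\in\mathcal A$ such that the elements $K_i=P^{1/2}s_iP^{1/2}$ satisfy $\sum_iK_i^2=1$ and*
$$\Big\|\sum_iK_i\otimes K_i^{\rm op}\Big\|_{\min}=\lambda,\qquad\Big\|\sum_iK_iyK_i\Big\|_2\le\lambda\|y\|_2\quad\text{whenever }\tau(y)=0 .$$

The number $\lambda$ is known as the norm of a generator of the free orthogonal quantum group, computed by Banica–Collins–Zinn-Justin [2]. The $K_i$ have the law of the coordinates on the free sphere of Banica–Goswami [3].

Theorem 1.1(a) is proved in Section 2, Theorem 1.2 in Sections 3 and 4, and Theorem 1.1(b) in Section 5.

## 2 Dyck Paths and Powers of a Channel

We first introduce a weight on Dyck paths and find its growth rate. We then show that it governs the powers of every unital channel.

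### 2.1 A Weighted Catalan Structure

Put $D_{-1}=0$, $D_0=1$ and $D_{j+1}=dD_j-D_{j-1}$. Then $D_j=q^{-j}(1-q^{2j+2})/(1-q^2)$ and $2<q^{-1}\le D_{j+1}/D_j\le d$. Define
$$\beta_j=D_{j-1}/D_j,\qquad\pi_0=1,\qquad\pi_j=1-\beta_j\pi_{j-1}.$$
With $Q=-q$, induction gives
$$\pi_j=\frac{1-Q^{j+2}}{(1+q)(1+Q^{j+1})},\qquad1-\pi_j=\frac{q(1-Q^j)}{(1+q)(1+Q^{j+1})}.\tag{2.1}$$

Consider the Markov chain that starts at $0$ and moves from $j$ to $j+1$ with probability $\pi_j$, and to $j-1$ otherwise. Let $p_r(j)$ be the probability that it is at $j$ at time $r$. The trajectories that are at $0$ at time $2m$ are the Dyck paths of semilength $m$, which correspond to the non-crossing pairings of $2m$ points. Matching each upstep with its downstep gives
$$p_{2m}(0)=\frac{\mathrm{Cat}_m}{(d+2)^m}\;\mathbb E\exp\Big(\sum_{j\ge0}\theta_jn_j\Big),\qquad\theta_j=\log\big((d+2)\pi_j(1-\pi_{j+1})\big).\tag{2.2}$$
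Here $\mathrm{Cat}_m$ is the Catalan number and $n_j$ counts the upsteps from height $j$ in a uniformly random Dyck path. By (2.1), $\theta_j=O(q^j)$.

**Lemma 2.1.** *For $m\ge1$ and $r\ge0$,*
$$p_{2m}(0)\ge(2m)^{-C}\lambda^{2m},\qquad\sum_jp_r(j)\,(j+1)q^{j/2}\le C\lambda^r .$$

*Proof.* For the first bound we may take $m$ large. Let $l=\lceil\log m/\log q^{-1}\rceil$. There are $\mathrm{Cat}_{m-l}\ge m^{-C}4^m$ paths that begin with $l$ upsteps, end with $l$ downsteps, and stay at height at least $l$ in between. On each of them the exponent in (2.2) is at least $-C$.

For the second bound let $b_k=\prod_{i=1}^k(1+Q^i)/(1-Q^i)$. These numbers are bounded above and below by positive constants. Their generating function satisfies $(1-t)b(t)=(1+Qt)b(Qt)$. Write $b(t)^2=\sum_jg_jt^j$, so that $g_j\asymp j+1$. Squaring the functional equation and comparing coefficients gives
$$(1-Q^{j+1})(g_{j+1}+g_{j-1})=2(1+Q^{j+1})g_j,\qquad g_{-1}=0 .$$
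By (2.1), the function $f_j=q^{j/2}g_j/(1-Q^{j+1})$ is therefore an eigenfunction of the chain with eigenvalue $\lambda$. Hence $\sum_jp_r(j)f_j=\lambda^rf_0$. ∎

### 2.2 A Representation for the Powers

Let $H_j\subset(\mathbb C^d)^{\otimes j}$ consist of the tensors annihilated by the contraction of any two neighbouring legs. It has dimension $D_j$, and the orthogonal projection $J_j$ onto it is the Jones–Wenzl projection. Let $a_{j,i}\colon H_{j+1}\to H_j$ be the restriction of $1\otimes e_i^*$. Wenzl's recursion [24] for $J_{j+1}$ says that
$$a_{j,i}a_{j,k}^*+\beta_j\,a_{j-1,i}^*a_{j-1,k}=\delta_{ik}1_{H_j}.\tag{2.3}$$

For a family $A=(A_1,\dots,A_d)$ of self-adjoint elements of a unital $*$-algebra, put
$$c_j(A)=\sum_ia_{j,i}\otimes A_i,\qquad V_j(A)=c_0(A)\cdots c_{j-1}(A),\qquad V_0(A)=1.$$
Let $B$ be a second such family. Let $z$ lie in a bimodule on which the $A_i$ act on the left and the $B_i$ on the right, and write $\Phi(z)=\sum_iA_izB_i$. Then (2.3) gives
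$$c_j(A)(1\otimes z)c_j(B)^*+\beta_j\,c_{j-1}(A)^*(1\otimes z)c_{j-1}(B)=1\otimes\Phi(z).\tag{2.4}$$

Call $A$ *spherical* if $\sum_iA_i^2=1$. In that case $c_jc_j^*=1-\beta_jc_{j-1}^*c_{j-1}$, so by induction
$$V_{j+1}(A)\,c_j(A)^*=\pi_jV_j(A).\tag{2.5}$$
For a word $\mathbf i$ write $A_{\mathbf i}=A_{i_1}\cdots A_{i_j}$. For spherical $A$ and $B$ define
$$\Psi_j(z)=\frac{V_j(A)(1\otimes z)V_j(B)^*}{\pi_0\cdots\pi_{j-1}}=\frac1{\pi_0\cdots\pi_{j-1}}\sum_{\mathbf i,\mathbf k}J_j(\mathbf i,\mathbf k)\,A_{\mathbf i}\,z\,B_{\mathbf k}^* .\tag{2.6}$$
These maps play the part of the non-backtracking operators of a graph.

**Proposition 2.2.** *If $A$ and $B$ are spherical then $\Phi^r=\sum_jp_r(j)\Psi_j$ for all $r\geq0$.*

*Proof.* Multiply (2.4) by $V_j(A)$ on the left and by $V_j(B)^*$ on the right. Using (2.5) and $\beta_j\pi_{j-1}=1-\pi_j$ we obtain
$$\Psi_j\Phi=\pi_j\Psi_{j+1}+(1-\pi_j)\Psi_{j-1}.\tag{2.7}$$
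Since $\Psi_0$ is the identity, the claim follows by induction on $r$. ∎

### 2.3 The Lower Bound

*Proof of Theorem 1.1(a).* Let $\Phi$ be a unital channel with Kraus operators $K_i$. The matrices
$$A_i=B_i=\begin{pmatrix}0&K_i^*\\K_i&0\end{pmatrix}$$
form a spherical family. Apply Proposition 2.2 with $r=2m$ and compress to the upper left corner. This writes $(\Phi^*\Phi)^m$ as $p_{2m}(0)$ times the identity of $M_N$ plus a completely positive map.

A completely positive map $X\mapsto\sum_a L_aXL_a^*$ has trace $\sum_a|\mathrm{Tr}L_a|^2\ge0$. Therefore
$$1+N^2\rho(\Phi)^{2m}\ \ge\ \mathrm{Tr}\,(\Phi^*\Phi)^m\ \ge\ N^2p_{2m}(0).\tag{2.8}$$
Take $N$ large and $m=\lfloor c\log N\rfloor$, with $c$ so small that Lemma 2.1 gives $p_{2m}(0)\ge2N^{-2}$. Then $\rho(\Phi)^{2m}\ge\frac12(2m)^{-C}\lambda^{2m}$, which proves the claim. ∎

## 3 Scaling a Semicircular Family

Put $\eta(y)=\sum_is_iys_i$. The family $P^{1/2}s_iP^{1/2}$ is spherical exactly when $\eta(P)=P^{-1}$. This is an infinite-dimensional case of the operator scaling problem of Gurvits [13]. We solve it by a continued fraction.

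### 3.1 Quantum Rotations

Let $\mathcal O$ be the reduced C\*-algebra of Wang's free orthogonal quantum group $O_d^+$ [23]. It is generated by the self-adjoint entries of a unitary $d\times d$ matrix $u=(u_{ab})$, and its Haar state $h$ is a faithful trace. For a non-crossing pairing $\sigma$ of $r$ points, let $t_\sigma\in(\mathbb C^d)^{\otimes r}$ be the indicator of the words that are constant on the pairs of $\sigma$. We use two published results.

**(Q1)** (Banica [1].) The $H_j$ carry pairwise inequivalent irreducible subrepresentations $u^{(j)}$ of $u^{\otimes j}$, and
$$H_n\otimes H_j\cong H_{|n-j|}\oplus H_{|n-j|+2}\oplus\dots\oplus H_{n+j}.$$
The matrix $(\mathrm{id}\otimes h)(u^{\otimes r})$ is the orthogonal projection onto the span of the $t_\sigma$. In particular its product with $J_r$ vanishes for $r\ge1$.

**(Q2)** (Fima–Vergnioux [10].) The adjoint representation, given by $\mathrm{ad}(u_{ab})\xi=\sum_iu_{ai}\,\xi\,u_{bi}$, is weakly contained in the regular representation once it is restricted to $L^2(\mathcal O)\ominus\mathbb C1$. That is, this restriction extends to a $*$-representation of $\mathcal O$.

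The free Wick formula reads $\tau(s_{\mathbf i})=\sum_\sigma t_\sigma(\mathbf i)$. By (Q1) the elements
$$\alpha(s_i)=\sum_bs_b\otimes u_{bi}$$
therefore have the same moments as the $s_i$; compare Curran [9]. So $\alpha$ extends to a trace-preserving embedding $\mathcal A\to\mathcal A\otimes_{\min}\mathcal O$.

From now on $c_j=c_j(s)$. We regard it as an operator from $H_{j+1}\otimes L^2(\mathcal A)$ to $H_j\otimes L^2(\mathcal A)$, and write $1_j$ for the identity at level $j$. Let $\mathcal C_l$ be the C\*-algebra generated by all $1_j$ and $c_j$ with $j\ge l$. Part (a) of the next lemma is a form of the graph model of Guionnet–Jones–Shlyakhtenko [12].

**Lemma 3.1.** *(a) Replace the $c_j$ by independent complex Gaussian matrices of size $D_jN\times D_{j+1}N$ with entries of variance $1/(D_jN)$. As $N\to\infty$, the trace and the norm of every $*$-polynomial converge in probability to those of the same polynomial in the $c_j$. In particular $(\sqrt2-1)^2\le c_jc_j^*\le(\sqrt d+1)^2$.*

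*(b) Decompose $H_n\otimes H_{j+1}$ and $H_n\otimes H_j$ as in (Q1). The block of $1_{H_n}\otimes c_j$ from $H_b$ to $H_a$ is a multiple of $c_a$ if $b=a+1$, a multiple of $c_b^*$ if $b=a-1$, and zero otherwise.*

*(c) $(\mathrm{id}\otimes\alpha)(c_j)=u^{(j)*}c_j\,u^{(j+1)}$.*

*Proof.* (a) By (2.3) and the definition of $H_j$,
$$\sum_ia_{j,i}^*a_{j,i}=1,\qquad\sum_ia_{j,i}a_{j,i}^*=D_{j+1}/D_j,\qquad\sum_ia_{j,i}a_{j+1,i}=0 .$$
Expand a moment of the $c_j$ by the free Wick formula, and evaluate each pairing by repeatedly removing an adjacent pair. Only these three scalar covariances occur. Matrices of size $D_j\times D_{j+1}$ with free circular entries of variance $1/D_j$ have the same covariances. They therefore have the same moments, and by faithfulness the same norms. Now apply the strong convergence theorem of Haagerup–Thorbjørnsen [14]. The bounds on $c_jc_j^*$ follow from the edges of the Marchenko–Pastur law.

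(b) The block has the form $\sum_i(1\otimes e_i^*)T\otimes s_i$ for an intertwiner $T\colon H_b\to H_a\otimes H_1$. By (Q1), $T=0$ unless $b=a\pm1$, and then $T$ is unique up to a scalar. The inclusion gives $c_a$, and $\xi\mapsto\sum_ia_{b,i}^*\xi\otimes e_i$ gives $c_b^*$.

(c) The inclusion $H_{j+1}\subset H_j\otimes H_1$ is an intertwiner, so $a_{j,b}u^{(j+1)}=u^{(j)}\sum_ia_{j,i}\otimes u_{bi}$. Tensor with $s_b$ and sum over $b$. ∎

### 3.2 A Continued Fraction

Call an operator $Y$ *$\kappa$-accretive* if $\|Y\|\le\kappa$ and $\operatorname{Re}Y\ge1/\kappa$. Its compressions are then $\kappa$-accretive and its inverse is $\kappa^3$-accretive. For such $Y\in B(H_l)\otimes\mathcal A$ and $k<l$ define
$$R_{l,l}(Y)=Y,\qquad R_{k,l}(Y)=\big(c_k\,R_{k+1,l}(Y)\,c_k^*\big)^{-1}.$$
Put $B_{k,l}=R_{k,l}(1)$ and $B_l=B_{0,l}\in\mathcal A$. We show that the recursion forgets its starting value, up to a scalar.

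**Lemma 3.2.** *If $Y$ is $\kappa$-accretive then $\tilde Y_k=B_{k,l}^{-1/2}R_{k,l}(Y)B_{k,l}^{-1/2}$ is $C_\kappa$-accretive. If moreover $Y\in\mathcal C_l$, then*
$$\operatorname{dist}(\tilde Y_k,\mathbb C1)\le C_\kappa\,q^{(l-k)/2}.$$

*Proof.* The operators $v_j=B_{j,l}^{1/2}c_jB_{j+1,l}^{1/2}$ satisfy $v_jv_j^*=1$ and $\tilde Y_j=(v_j\tilde Y_{j+1}v_j^*)^{-1}$. Use the isometry $(v_j\cdots v_{l-1})^*$ to identify level $j$ with a subspace $U_j$ of level $l$. Then $U_0\subset\dots\subset U_l$, and $\tilde Y_j$ is the inverse of the compression of $\tilde Y_{j+1}$ to $U_j$.

Let $Z_j=\tilde Y_j$ if $l-j$ is even and $Z_j=\tilde Y_j^{-1}$ otherwise. Starting from $Z_l=Y$, we pass from $Z_{j+1}$ to $Z_j$ alternately by compressing and by taking a Schur complement. Deleting one block of a matrix commutes with eliminating another, and successive eliminations can be done at once. Writing subscripts for compressions, we get
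$$Z_k^{-1}=\big((Y_E)^{-1}\big)_{U_k},\tag{3.1}$$
where $E$ is the sum of $U_k$ and the eliminated spaces $U_{l-1}\ominus U_{l-2},\ U_{l-3}\ominus U_{l-4},\dots$. This proves the first claim.

For the second we may assume by approximation that $Y$ is a polynomial in the generators of $\mathcal C_l$. Pass to the Gaussian matrices of Lemma 3.1(a). The flag $(U_j)$ depends only on $c_0,\dots,c_{l-1}$, so it is independent of $Y$. Multiplying $c_{l-1}$ on the right by a unitary fixes every $B_{j,l}$ and rotates the flag. Hence the flag is uniformly distributed, and given $Y$ and $E$ the space $U_k$ is uniform in $E$.

We have $\dim E\ge D_lN/(2d)$, so $\dim U_k/\dim E\le Cq^{l-k}$. Apply concentration on the unit sphere of $E$ and take a union bound over a net of the unit sphere of $U_k$. With probability tending to one, the right-hand side of (3.1) is then within
$$C\|(Y_E)^{-1}\|\sqrt{\dim U_k/\dim E}$$
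of a scalar. Strong convergence extends to inverses and square roots, so this bound passes to the limit. Since $Z_k^{-1}$ is $C_\kappa$-accretive, the bound for $Z_k$ follows. ∎

Apply the lemma to $Y=(c_lc_l^*)^{-1}$. It gives a scalar $t>0$ with
$$tB_{k,l}\le B_{k,l+1}\le t\,(1+Cq^{(l-k)/2})B_{k,l}.$$
The errors are summable in $l$. Hence there is a positive invertible $P_0\in\mathcal A$ such that, for all $k\le l$,
$$\|B_{k,l}\|\,\|B_{k,l}^{-1}\|\le C,\qquad\|B_l/\tau(B_l)-P_0\|\le Cq^{l/2}.\tag{3.2}$$

### 3.3 The Fixed Point

To identify the limit we use a non-linear counterpart of (2.7).

**Lemma 3.3.** *For $n\ge2$, $\eta(B_n)^{-1}$ is a linear combination of $B_{n+1}$ and $B_{n-1}$ with non-negative coefficients.*

*Proof.* Given surjections $T_j\colon\mathcal H_{j+1}\to\mathcal H_j$ for $0\le j<m$, consider the block operator with quadratic form
$$2\operatorname{Re}\sum_j\langle x_j,T_jx_{j+1}\rangle-\mathrm i\|x_m\|^2 .$$
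Eliminating $x_m,\dots,x_1$ in turn shows that it is invertible. The $(0,0)$ entry of its inverse is $\mathrm iY_0$, where $Y_m=1$ and $Y_j=(T_jY_{j+1}T_j^*)^{-1}$.

For the chain $c_0,\dots,c_{m-1}$ call this operator $X_m$; the entry is $\mathrm iB_m$. For the chain
$$c_0,\ 1_{H_1}\otimes c_0,\ \dots,\ 1_{H_1}\otimes c_{n-1}$$
call it $X$; the entry is $\mathrm i\,\eta(B_n)^{-1}$.

In the second chain write $\xi_0$ for the first variable. Split the variable at $H_1\otimes H_j=H_{j+1}\oplus H_{j-1}$ as $(\xi_{j+1},\xi'_{j-1})$, with no second component when $j=0$. By Lemma 3.1(b),
$$1_{H_1}\otimes c_j=\begin{pmatrix}c_{j+1}&\mu_jc_j^*\\0&\gamma_jc_{j-1}\end{pmatrix}$$
for scalars $\mu_j,\gamma_j$. Surjectivity forces $\gamma_j\ne0$ for $j\ge1$.

Now collect the terms of the form of $X$ according to the $c_j$ they contain. For $j\le n-2$ we get twice the real part of
$$\big\langle(\xi_j,\xi_j'),(L_j\otimes c_j)(\xi_{j+1},\xi'_{j+1})\big\rangle,$$
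where $L_j$ is a triangular $2\times2$ matrix with diagonal $1,\gamma_{j+1}$. The remaining terms are
$$2\operatorname{Re}\big(\langle\xi_{n-1}+\mu_{n-1}\xi'_{n-1},c_{n-1}\xi_n\rangle+\langle\xi_n,c_n\xi_{n+1}\rangle\big)-\mathrm i\|\xi_{n+1}\|^2-\mathrm i\|\xi'_{n-1}\|^2 .$$

Introduce new variables $\zeta_j=\xi_j$ for $j\ge n$, and $(\zeta_{n-1},\zeta'_{n-1})=(\xi_{n-1}+\mu_{n-1}\xi'_{n-1},\xi'_{n-1})$. Each $L_j$ is invertible. So for $j=n-2,\dots,0$ in turn we can choose an invertible scalar change of variables $(\xi_j,\xi_j')\mapsto(\zeta_j,\zeta_j')$ that makes the coefficient of $c_j$ the identity matrix.

In the new variables the form is that of $X_{n+1}\oplus X_{n-1}$. If $\xi_0=a\zeta_0+a'\zeta_0'$, comparing inverses gives $\eta(B_n)^{-1}=|a|^2B_{n+1}+|a'|^2B_{n-1}$. ∎

Divide the identity of Lemma 3.3 by its trace and let $n\to\infty$. By (3.2), $\eta(P_0)^{-1}$ is a multiple of $P_0$. Hence a positive multiple $P$ of $P_0$ satisfies $\eta(P)=P^{-1}$. By Lemma 3.1(c) and induction, $\alpha(B_l)=B_l\otimes1$, so $\alpha(P)=P\otimes1$. We have proved the following.

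**Proposition 3.4.** *The family $K_i=P^{1/2}s_iP^{1/2}$ is spherical, and $\alpha(K_i)=\sum_bK_b\otimes u_{bi}$.*

## 4 The Edge of the Spectrum

We now complete the proof of Theorem 1.2. In this section $\Phi(y)=\sum_iK_iyK_i$, a self-adjoint operator on $L^2(\mathcal A)$.

Let $\mathcal N_0$ be the span of the elements $\sum_{\mathbf i}t_\sigma(\mathbf i)s_{\mathbf i}$. It is the smallest unital algebra closed under $\eta$. By (Q1) the trace-preserving map $\mathsf E=(\mathrm{id}\otimes h)\alpha$ takes values in the closure $\mathcal N$ of $\mathcal N_0$. In particular $P=\mathsf E(P)\in\mathcal N$. We treat $\ker\mathsf E$ and $\mathcal N$ separately.

### 4.1 The Non-Invariant Part

**Lemma 4.1.** *We have $\|\sum_iK_i\otimes K_i^{\rm op}\|_{\min}=\lambda$. If $\mathsf E(y)=0$ then $\|\Phi^ry\|_2\le\lambda^r\|y\|_2$ for all $r$.*

*Proof.* By Proposition 3.4 and (Q1), the vector $(\tau(K_{\mathbf i}))_{\mathbf i}$ lies in the span of the $t_\sigma$. It is therefore annihilated by $J_j$ for $j\ge1$. Apply Proposition 2.2 to the bimodule $L^2(\mathcal A)\otimes L^2(\mathcal A)$. By (2.6) only the term $j=0$ contributes to the trace, so the $r$th moment of $\sum_iK_i\otimes K_i^{\rm op}$ is $p_r(0)$. Lemma 2.1 and faithfulness give the first claim.

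Let $\ell_a$ and $r_a$ denote left and right multiplication by $K_a$. Consider
$$T=\sum_{a,b}\ell_ar_b\otimes u_{ab}\in B(L^2(\mathcal A))\otimes_{\min}\mathcal O .$$
The families $(\ell_a\otimes1)_a$ and $(\sum_br_b\otimes u_{ab})_a$ are spherical and commute with each other. So Proposition 2.2 applies to $T$, with the second family regarded as a right action of the opposite algebra. By (2.6) and (Q1), $\mathrm{id}\otimes h$ annihilates the terms with $j\ge1$. Thus $(\mathrm{id}\otimes h)(T^r)=p_r(0)1$. As $\mathrm{id}\otimes h$ is faithful, $\|T\|=\lambda$.

By Proposition 3.4, the isometry $\alpha\colon L^2(\mathcal A)\to L^2(\mathcal A)\otimes L^2(\mathcal O)$ intertwines $\Phi$ with $\sum_{a,b}\ell_ar_b\otimes\mathrm{ad}(u_{ab})$. If $\mathsf E(y)=0$ then $\alpha(y)$ lies in $L^2(\mathcal A)\otimes(L^2(\mathcal O)\ominus\mathbb C1)$. On this invariant subspace the latter operator has norm at most $\|T\|$, by (Q2). ∎

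### 4.2 The Invariant Part

Here $\Psi_n$ denotes the map (2.6) on $\mathcal A$ with $A=B=K$.

**Lemma 4.2.** *For $z\in P^{-1/2}\mathcal N_0P^{-1/2}$ we have $\|\Psi_n(z)-\tau(z)1\|\le C_z(n+1)q^{n/2}$.*

*Proof.* We identify $\Psi_n$ with a derivative of the continued fraction and then apply Lemma 3.2.

*Step 1: locality.* Let $\mathcal L_m$ be the set of $y\in\mathcal A$ such that $1_{H_n}\otimes y\in\mathcal C_{n-m}$ for all $n\ge m$. These are increasing unital C\*-algebras. By (2.4), $\eta(\mathcal L_m)\subset\mathcal L_{m+1}$. So $z'=P^{1/2}zP^{1/2}$ lies in some $\mathcal L_{m_0}$.

The operator $1_{H_n}\otimes B_m$ is the continued fraction of the operators $1_{H_n}\otimes c_j$ with $j<m$. By Lemma 3.1(b) their blocks lie in $\mathcal C_{n-m}$. Hence $B_m\in\mathcal L_m$. By (3.2) there are positive multiples $y_m\in\mathcal L_m$ of $B_m$, uniformly bounded above and below, with $\|y_m-P\|\le Cq^{m/2}$.

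*Step 2: a holomorphic map.* Let $\Omega$ be the interior of the set of $\kappa$-accretive elements of $\mathcal A$. It is convex. Choose $\kappa$ so that $\Omega$ contains balls of a fixed radius around $P$ and around every $y_m$. By Lemma 3.2 the holomorphic maps
$$F_n(y)=R_{0,n}(1_{H_n}\otimes y)/\tau(B_n)$$
are bounded on $\Omega$, uniformly in $n$. Let $\bar F_n$ be $F_n$ followed by the quotient map onto $\mathcal A/\mathbb CP$. We claim that
$$\|\bar F_n(y)\|\le Cq^{(n-m)/2}\qquad\text{for }y\in\Omega\cap\mathcal L_m,\ m\le n.\tag{4.1}$$

Put $l=n-m$. The operators
$$Y=R_{l,n}(1_{H_n}\otimes y)/\|B_{l,n}\|,\qquad Y'=B_{l,n}/\|B_{l,n}\|$$
lie in $\mathcal C_l$. They are $C$-accretive by Lemma 3.2 and (3.2). By homogeneity, $F_n(y)=R_{0,l}(Y)/\tau(R_{0,l}(Y'))$. By Lemma 3.2 the denominator is comparable to $\tau(B_l)$, and the numerator is $B_l^{1/2}(t+O(q^{l/2}))B_l^{1/2}$ for a bounded scalar $t$. Now (3.2) gives (4.1).

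Let $n\ge m_0$. Cauchy's estimates on $\Omega\cap\mathcal L_{m+1}$ show that for $m_0\le m<n$,
$$\|D\bar F_n(y_{m+1})z'-D\bar F_n(y_m)z'\|\le C_zq^{(n-m)/2}\|y_{m+1}-y_m\|\le C_zq^{n/2}.$$
The same bound holds for $D\bar F_n(y_{m_0})z'$, by (4.1). It also holds for $D\bar F_n(P)z'-D\bar F_n(y_n)z'$, because $F_n$ is bounded on $\Omega$. Adding these terms,
$$\|D\bar F_n(P)z'\|\le C_z(n+1)q^{n/2}.\tag{4.2}$$

*Step 3: the derivative at $P$.* Write $k_j=c_j(K)$ and $V_j=V_j(K)$. Then $R_{0,n}(1\otimes(P+tz'))=P^{1/2}Y_0(t)P^{1/2}$, where
$$Y_n(t)=1+t(1\otimes z),\qquad Y_j(t)=(k_jY_{j+1}(t)k_j^*)^{-1}.$$
By (2.5) and downward induction, $V_jY_j(0)=\omega_jV_j$, where $\omega_n=1$ and $\omega_j=(\pi_j\omega_{j+1})^{-1}$. Differentiating the recursion therefore gives
$$V_jY_j'(0)V_j^*=-\omega_j^2\,V_{j+1}Y_{j+1}'(0)V_{j+1}^* .$$
So $Y_0'(0)$ equals $\Psi_n(z)$ times a constant independent of $z$. Taking $z=1$ shows that the constant is $(-1)^n\omega_0$. With $t_n=\omega_0/\tau(B_n)$ we get
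$$F_n(P)=t_nP,\qquad DF_n(P)z'=(-1)^nt_n\,P^{1/2}\Psi_n(z)P^{1/2}.$$

By Lemma 3.2 and (3.2), $t_n\ge c$. Hence (4.2) bounds the distance from $\Psi_n(z)$ to $\mathbb C1$. Finally $\tau\circ\Psi_n=\tau$ by (2.7), and the lemma follows. ∎

*Proof of Theorem 1.2.* By Proposition 3.4 and Lemma 4.1 it remains to bound $\Phi$ on $1^\perp$. Let $\mathcal S\subset L^2(\mathcal A)$ be the spectral subspace of $\Phi$ for $[-\lambda,\lambda]$. It contains every $y$ with $\|\Phi^ry\|_2=O(\lambda^r)$. So it contains $\ker\mathsf E$, by Lemma 4.1.

For $z$ as in Lemma 4.2, Proposition 2.2 and Lemma 2.1 give
$$\|\Phi^r(z-\tau(z)1)\|\le C_z\sum_jp_r(j)(j+1)q^{j/2}\le C_z'\lambda^r .$$
Such $z$ are dense in $\mathcal N$, so $\mathcal S$ contains all traceless elements of $\mathcal N$. A traceless $y\in\mathcal A$ is the sum of $\mathsf E(y)$ and $y-\mathsf E(y)$, and thus lies in $\mathcal S$. ∎

## 5 Matrix Models

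Let $G=(G_1,\dots,G_d)$ be independent $N\times N$ GUE matrices, normalised to converge to $s$. We write $\mathrm{tr}$ for the normalised trace and use it to define the norm $\|\cdot\|_2$ on $M_N$. Fix self-adjoint non-commutative polynomials $f_1,\dots,f_d$ and put
$$\Phi_N(X)=\sum_if_i(G)Xf_i(G).$$
The same matrices act on both sides, so results on independent tensor factors do not apply. We prove what we need directly.

**Proposition 5.1.** *Suppose that $\|\sum_if_i(s)\otimes f_i(s)^{\rm op}\|_{\min}\le\theta_0$ and that $\|\sum_if_i(s)yf_i(s)\|_2\le\theta_0\|y\|_2$ whenever $\tau(y)=0$. Let $\theta>\theta_0$. With probability tending to one, $\Phi_N$ has at most one eigenvalue of modulus at least $\theta$, counted with multiplicity.*

In the next two subsections constants may also depend on the $f_i$ and on the thresholds $\theta_0,\theta_1,\theta$. We put $\gamma=\max_i\|G_i\|$ and use the standard bound $\mathbb P(\gamma>3+t)\le Ce^{-cN(1+t)^2}$ for $t\geq0$.

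### 5.1 Counting the Outliers

The first step follows the polynomial method of Chen–Garza-Vargas–Tropp–van Handel [6, 7].

**Lemma 5.2.** *For $\theta_1>\theta_0$, the expected number of eigenvalues of $\Phi_N$ outside $[-\theta_1,\theta_1]$ is bounded in $N$.*

*Proof.* Choose $L>\theta_1$ with $\|\Phi_N\|\le L\max(1,\gamma/3)^C$. Let $T_m$ be the $m$th Chebyshev polynomial rescaled to $[-L,L]$, where $m\geq 1$. Outside this interval $|T_m(x)|\le|2x/L|^m$. Hence, for $C_1$ large and $N\ge C_1m$,
$$\mathbb E\big[\|T_m(\Phi_N)\|;\ \gamma>3\big]\le Ce^{-cN}.\tag{5.1}$$

We have $\mathrm{Tr}\,\Phi_N^r=\sum_{\mathbf i}|\mathrm{Tr}f_{\mathbf i}(G)|^2$. By the genus expansion,
$$N^{-2}\,\mathbb E\,\mathrm{Tr}\,T_m(\Phi_N)=\varphi_m(N^{-2})$$
for a polynomial $\varphi_m$ of degree at most $Cm$. Moreover $\varphi_m(0)=\int T_m\,d\nu$, where $\nu$ is the law of $\sum_if_i(s)\otimes f_i(s)^{\rm op}$. By (5.1), $|\varphi_m(N^{-2})|\le C$ for $N\ge C_1m$.

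Let $N_0=C_2m^2$ for a large integer $C_2$, and let $M$ be the maximum of $|\varphi_m|$ on $[0,N_0^{-2}]$. The Markov brothers' inequality gives $|\varphi_m'|\le Cm^2N_0^2M$ there. Every point of the interval is within $2N_0^{-3}$ of some $N^{-2}$ with $N\ge N_0$. So $M\le C+Cm^2M/N_0$, and hence $M\le2C$. It follows that
$$|\varphi_m(N^{-2})-\varphi_m(0)|\le Cm^6N^{-2}\tag{5.2}$$
for $N\ge N_0$. For $C_1m\le N<N_0$ the same bound holds because both terms are bounded.

Take a smooth $\chi\colon\mathbb R\to[0,1]$ that vanishes on $[-\theta_0,\theta_0]$ and equals $1$ outside $[-\theta_1,\theta_1]$. Its Chebyshev coefficients on $[-L,L]$ decay faster than any power. Truncate its expansion at degree $N/C_1$ and apply (5.1) and (5.2). This gives
$$N^{-2}\,\mathbb E\,\mathrm{Tr}\,\chi(\Phi_N)=\int\chi\,d\nu+O(N^{-2}),$$
and the integral vanishes. ∎

### 5.2 Locating the Outliers

We next show that outlying eigenvectors are close to polynomials in $G$ of bounded degree. Their eigenvalues are then visible in $L^2(\mathcal A)$.

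*Proof of Proposition 5.1.* Fix $\theta_1\in(\theta_0,\theta)$. Take a smooth $\chi\colon\mathbb R\to[0,1]$ that vanishes on $[-\theta_1,\theta_1]$ and equals $1$ outside $(-\theta,\theta)$. Put $\Pi=\chi(\Phi_N)$, and let $\Pi'$ be the spectral projection of $\Phi_N$ outside $[-\theta_1,\theta_1]$. Write $\|\cdot\|_{\rm HS}$ for the unnormalised Hilbert–Schmidt norm of an operator on $M_N$. By Lemma 5.2, $\mathbb E\|\Pi\|_{\rm HS}^2\le C$.

*Step 1: approximation in low degree.* Let $\partial_a$ run over the derivatives in the independent standard Gaussian coordinates of $G$. The divided difference of $\chi$ is bounded, and it vanishes when both arguments lie in $[-\theta_1,\theta_1]$. Therefore
$$\|\partial_a\Pi\|_{\rm HS}^2\le C\|(\partial_a\Phi_N)\Pi'\|_{\rm HS}^2 .$$

The map $\partial_a\Phi_N$ is a linear combination of boundedly many maps $X\mapsto AE_aBXD$ and $X\mapsto AXBE_aD$. Here $A,B,D$ are monomials in $G$, and $E_a=\partial_aG_i$ for some $i$. Since $\sum_aE_aME_a=\mathrm{tr}(M)1$ for every matrix $M$, we get
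$$\sum_a\|(\partial_a\Phi_N)X\|_2^2\le C(1+\gamma)^C\|X\|_2^2 .$$
Lemma 5.2, the tail bound for $\gamma$, and $\mathrm{Tr}\,\Pi'\le N^2$ now give $\mathbb E\sum_a\|\partial_a\Pi\|^2_{\rm HS}\le C$.

Let $\Pi_k$ be the Hermite expansion of $\Pi$ truncated at degree $k$. The bound just proved yields
$$\mathbb E\|\Pi-\Pi_k\|_{\rm HS}^2\le C/k,\qquad\mathbb E\|\Pi_k\|_{\rm HS}^2\le C.\tag{5.3}$$

*Step 2: invariant theory.* The polynomial $\Pi_k$ is equivariant under unitary conjugation, because $\Pi$ is and the law of $G$ is invariant. By Procesi's theorem [19], polynomial invariants of matrices under conjugation are polynomials in traces of words. Apply this to $\mathrm{tr}(X'\,\Pi_k(X))$, which is bilinear in $X$ and $X'$. We obtain $\Pi_k=S+S'$, where
$$S(X)=\sum_{\mathbf i,\mathbf j}a_{\mathbf i\mathbf j}\,G_{\mathbf i}XG_{\mathbf j},\qquad S'(X)=\sum_{\mathbf i,\mathbf j}b_{\mathbf i\mathbf j}\,G_{\mathbf i}\,\mathrm{tr}(G_{\mathbf j}X).$$
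The words have length at most $k$ and the coefficients are random scalars.

Let $W$ be the projection of $M_N$ onto the span of these $G_{\mathbf i}$. Then $(1-W)S'=0$. The $s_{\mathbf i}$ are linearly independent. So for fixed $k$, with probability tending to one, $\gamma\le3$ and the Gram matrix of the $G_{\mathbf i}$ is bounded below. On this event $\|S\|\le C_k\|S\|_{\rm HS}/N$. Also
$$\|S\|_{\rm HS}\le\|(1-W)\Pi_k\|_{\rm HS}+\|WS\|_{\rm HS}\le\|\Pi_k\|_{\rm HS}+C_k\|S\| .$$
Hence $\|S\|\to0$ in probability. Together with (5.3), this gives for each $\delta>0$
$$\limsup_{N\to\infty}\mathbb P\big(\|(1-W)\Pi\|>\delta\big)\le C/(k\delta^2).\tag{5.4}$$

*Step 3: conclusion.* Suppose that $\|(1-W)\Pi\|\le\delta$ and that two eigenvalues have modulus at least $\theta$. The span of their eigenvectors contains a traceless $X$ with $\|X\|_2=1$. Then $\Pi X=X$, so $\|X-WX\|_2\le\delta$. Moreover $WX$ is traceless, because $W1=1$.

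Traces of words in $G$ converge in probability to those in $s$. The second hypothesis therefore gives $\|\Phi_NWX\|_2\le\theta_0+o(1)$, uniformly in $X$. Thus
$$\theta\le\|\Phi_NX\|_2\le\theta_0+C\delta+o(1),$$
where $C$ does not depend on $k$. For small $\delta$ this is impossible. Letting $k\to\infty$ in (5.4) finishes the proof. ∎

### 5.3 The Upper Bound

Polynomial approximation gives families that are only nearly spherical. We correct them with an error that does not depend on $N$.

**Lemma 5.3.** *For $\theta<1$ there are $\varepsilon_0,C>0$, depending only on $d$ and $\theta$, with the following property. Let $A_i\in M_N$ be Hermitian with $\varepsilon=\|1-\sum_iA_i^2\|\le\varepsilon_0$, and suppose that $X\mapsto\sum_iA_iXA_i$ has no eigenvalue below $-\theta$. Then there is a spherical family $A'$ in $M_N$ with $\max_i\|A_i'-A_i\|\le C\varepsilon$.*

*Proof.* For Hermitian $y$ and small $\varepsilon_0$, expanding the squares gives
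$$\sum_i\|A_iy+yA_i\|_2^2\ge2(1-\varepsilon-\theta)\|y\|_2^2\ge c\|y\|_2^2 .\tag{5.5}$$
We transfer this to the trace norm. Ricard [21] proved that the Mazur map $x\mapsto\operatorname{sgn}(x)|x|^{1/2}$ is $\frac12$-Hölder from the unit ball of non-commutative $L^1$ to $L^2$, with a universal constant.

Let $x$ be Hermitian with $\|x\|_1=1$, and let $y$ be its image under this map. Put
$$\tilde x=x\oplus(-x),\qquad\tilde y=y\oplus(-y),\qquad\tilde A=\begin{pmatrix}0&A_i\\A_i&0\end{pmatrix},\qquad U=e^{\mathrm i\tilde A}.$$
As $\|\tilde A\|\le2$, comparing entries in an eigenbasis of $\tilde A$ gives the first inequality in
$$\|[\tilde A,\tilde y]\|_2^2\le C\|U\tilde yU^*-\tilde y\|_2^2\le C\|U\tilde xU^*-\tilde x\|_1\le C\|[\tilde A,\tilde x]\|_1 .$$
The second is Ricard's estimate, and the third follows by differentiating $e^{\mathrm it\tilde A}\tilde xe^{-\mathrm it\tilde A}$ in $t$. The blocks of these commutators are the anticommutators of $A_i$ with $y$ and with $x$. So (5.5) yields
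$$\|x\|_1\le C\sum_i\|A_ix+xA_i\|_1 .$$

By duality there are Hermitian $\Delta_i$ with $\|\Delta_i\|\le C\varepsilon$ and
$$\sum_i(A_i\Delta_i+\Delta_iA_i)=1-\sum_iA_i^2 .$$
The family $A+\Delta$ has defect $\|\sum_i\Delta_i^2\|\le dC^2\varepsilon^2\le\varepsilon/2$. The bound (5.5), with $c/2$ in place of $c$, holds on a fixed operator norm neighbourhood of $A$. For small $\varepsilon_0$ we can therefore iterate with the same constants. The iterates converge to a spherical family within $2C\varepsilon$ of $A$. ∎

*Proof of Theorem 1.1(b).* Let $\delta>0$ be small. Choose self-adjoint polynomials with $\|f_i(s)-K_i\|\le\delta$. By Theorem 1.2 the hypotheses of Proposition 5.1 hold with $\theta_0=\lambda+C\delta$. By that proposition and [14], for all large $N$ there is a realisation $A_i=f_i(G)$ such that

- $\|1-\sum_iA_i^2\|\le C\delta$, and
- $\Phi_N$ has at most one eigenvalue of modulus above $\lambda+C\delta$.

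Since $\mathrm{tr}\,\Phi_N(1)\ge1-C\delta$, this exceptional eigenvalue exists and is positive. Lemma 5.3 therefore applies with $\theta=(1+\lambda)/2$. It gives a unital channel $\Phi'$ with Hermitian Kraus operators and $\|\Phi'-\Phi_N\|\le C\delta$.

By Weyl's inequalities, $\Phi'$ has at most one eigenvalue of modulus above $\lambda+C\delta$. This must be the eigenvalue $1$ of the identity matrix. Hence $\rho(\Phi')\le\lambda+C\delta$, with $C$ depending only on $d$. ∎

## 6 Examples

We finish by comparing the optimal channels with some familiar ones.

**Example 6.1.** For $d=3$ the optimum is $2/\sqrt5\approx0.894$, against the Ramanujan value $0.943$. For $d=4$ the two values are $0.816$ and $0.866$. In general the Ramanujan value in degree $d+1$ is $2/\sqrt{d+2+1/d}$. So dropping unitarity is worth almost one extra Kraus operator.

**Example 6.2.** The gain is already visible in the fourth moment. There are two Dyck paths of semilength $2$, and (2.8) gives
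$$N^{-2}\,\mathrm{Tr}\,(\Phi^*\Phi)^2\ge p_4(0)=\frac2{d(d+1)}.$$
By the proof of Lemma 4.1, our channels approach this value as $N\to\infty$ and then $\delta\to0$. For independent Haar unitaries the limit is the larger number $(2d-1)/d^3$, the return probability of the $d$-regular tree.

**Example 6.3.** Without self-adjointness one cannot replace $\rho$ by the second largest modulus of an eigenvalue. On $(\mathbb C^k)^{\otimes n}$, with $k,n\ge2$, consider the channel that discards the first factor and appends a maximally mixed last one. It is unital of degree $k^2$. Its $n$th power is $X\mapsto\mathrm{tr}(X)1$, so all its non-trivial eigenvalues vanish, while $\rho=1$.
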